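\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremint}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\HM}{H_{\mathcal M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coker}{coker}
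\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The Beilinson--Hodge conjecture]{Tame symbols, logarithmic forms and counterexamples to the Beilinson--Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Beilinson--Hodge conjecture for Milnor $K$-theory is false in every degree $n\ge 2$. It fails for $K_2$ of an affine surface and for $K_3$ of the complement of an irreducible surface in $\A^3$, both defined over a field of transcendence degree one over $\Q$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a smooth complex variety, a logarithmic one-form with periods in $2\pi i\,\mathbb Z$ is the logarithmic derivative of a unit. Beilinson \cite{Be} proposed a common generalization of this fact and of the Hodge conjecture: every Hodge class in the cohomology of a smooth variety should come from motivic cohomology.

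Jannsen \cite[\S 9]{Ja} showed that this is too much to ask. Using Mumford's theorem \cite{Mu}, he found a Hodge class in $H^3(U,\Q(2))$ which is not motivic, where $U$ is a surface with finitely many points removed. This example has no bearing on the case where the degree equals the twist, which is the case of logarithmic forms and Milnor $K$-theory, and there the conjecture has been maintained. To state it, let $U$ be a smooth quasi-projective variety over $\C$ and put
\[
\Hdg^n(U):=\Hom_{\mathrm{MHS}}(\Q,H^n(U,\Q(n)))=H^n(U,\Q(n))\cap F^nH^n(U,\C).
\]
The \emph{Beilinson--Hodge conjecture} asserts that the cycle class map
\[
\cl:\HM^n(U,n)=\mathrm{CH}^n(U,n)\otimes\Q\longrightarrow \Hdg^n(U)
\]
is surjective for all $U$ and all $n$ (see \cite{AS}, \cite{AK1}, \cite{Ch}, \cite{dJL}).

Asakura and Saito \cite{AS} obtained positive results for general open complete intersections. Arapura and Kumar \cite{AK1} proved the conjecture for semi-abelian varieties and for products of curves, and Chatzistamatiou \cite{Ch} proved it for rational varieties when $n=2$. De Jeu and Lewis \cite{dJL} related it to kernels of Abel--Jacobi maps. As far as we know, no counterexample had been found for any $n$. Let $t\in\C$ be transcendental. Our results are the following.

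\begin{theoremint}\label{int-surface}
There is a smooth affine surface $U$, defined over $\Qbar(t)$, such that $\Hdg^2(U)$ has dimension one and $\cl:\HM^2(U,2)\to\Hdg^2(U)$ is zero.
\end{theoremint}

\begin{theoremint}\label{int-affine}
For every $n\ge 3$ there is a hypersurface $Y\subset\A^n$, defined over $\Qbar(t)$, such that the conjecture fails in degree $n$ for $\A^n\setminus Y$. For $n=3$ one can take $Y$ irreducible.
\end{theoremint}

By Chatzistamatiou's theorem the bound $n\ge3$ cannot be lowered. From degree three on, every variety with a non-zero Hodge class is an open subset of a counterexample:

\begin{theoremint}\label{int-all}
Every smooth quasi-projective complex variety $U$ is a dense open subset of a smooth quasi-projective variety $U'$ such that, for all $n\ge3$, the restriction $\Hdg^n(U')\to\Hdg^n(U)$ is bijective and $\cl:\HM^n(U',n)\to\Hdg^n(U')$ is zero.
\end{theoremint}

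(These follow from Theorems \ref{surface}, \ref{affine} and \ref{all} below.) We also write down a one-parameter family of threefolds with constant $H^3=\Q(-3)$, for which the conjecture holds exactly at the algebraic values of the parameter. The same threefolds disprove the $\ell$-adic analogue of the conjecture over finitely generated fields, studied in \cite{AK2} (see Corollary \ref{cor-example}). Two weaker conjectures are not affected by our results: Jannsen's, for varieties defined over $\Qbar$, and the one at the generic point in \cite{dJL}. If the former is true, then transcendence degree one is the least possible.

As in Jannsen's example, the obstructions lie in groups which should be $\mathrm{Ext}^2$-groups of motives, and mixed Hodge structures cannot see them. For $n\ge3$ we add divisors to $U$ along which the tame symbols are constants in $K_{n-1}(\C)$. This does not change the Hodge classes, and we detect the constants with absolute differentials, a method which goes back to Mumford and Bloch \cite{Mu}, \cite{Bl}. In degree two this approach breaks down, because Hodge structures do see constants in $\C^\times$. There we use a $\Gm$-torsor over an affine hyperelliptic curve, for which the obstruction lies in $SK_1$ of the curve. The Hodge class has many possible lifts, and we exclude all of them by taking residues in the variable $t$. A general projection of this surface to $\A^3$ then gives Theorem \ref{int-affine}.

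\section{Notations}

Varieties are integral and quasi-projective. All $K$-groups and motivic cohomology groups have rational coefficients: for a field $F$ and a smooth scheme $X$ over a field we put
\[
K_n(F):=K_n^M(F)\otimes\Q,\qquad \HM^i(X,j):=\mathrm{CH}^j(X,2j-i)\otimes\Q .
\]
The group $K_1(F)=F^\times\otimes\Q$ is often written multiplicatively. We use the standard properties of motivic cohomology (see \cite{MVW}): pull-backs, products, finite push-forwards, homotopy invariance, localization sequences and compatibility with filtered unions of smooth algebras. For a field one has $\HM^i(F,n)=0$ if $i>n$, and $\HM^n(F,n)=K_n(F)$ by the theorem of Nesterenko--Suslin and Totaro.

We regard $H^n(U,\Q(n))$ as the subspace $(2\pi i)^nH^n(U,\Q)$ of $H^n(U,\C)$. The map $\cl$ is compatible with pull-backs, products and residues, and sends a unit $f$ to the class of $df/f$.

\section{Symbols and Hodge classes}

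\subsection{Tame symbols}

For a discrete valuation $v$ with uniformizer $\pi$, the tame symbol $\partial_v$ is determined by
\[
\partial_v\{\pi,u_2,\dots,u_n\}=\{\bar u_2,\dots,\bar u_n\},\qquad \partial_v\{u_1,\dots,u_n\}=0,
\]
where the $u_i$ are units. Up to sign it is the residue map of motivic cohomology. We need two classical facts.

\begin{itemize}
\item[(K1)] (Kato \cite{Ka}) Let $X$ be a variety. For a point $x\in X$ and a point $y$ of codimension one in $\overline{\{x\}}$, consider the map $\sum_{y'}N_{\kappa(y')/\kappa(y)}\circ\partial_{y'}$ from $K_n(\kappa(x))$ to $K_{n-1}(\kappa(y))$, where $y'$ runs over the points above $y$ in the normalization of $\overline{\{x\}}$. The sum $\partial$ of all these maps satisfies $\partial\circ\partial=0$.
\item[(K2)] (Milnor \cite[Theorem 2.3]{Mi}) An element of $K_n(F(w))$ whose tame symbols vanish at all closed points of $\A^1_F$ comes from $K_n(F)$.
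\end{itemize}

\begin{definition}
For a smooth complex variety $U$, let $K_n^{\ur}(U)\subset K_n(\C(U))$ be the subspace of elements whose tame symbols vanish along all prime divisors of $U$.
\end{definition}

Restriction to the generic point maps $\HM^n(U,n)$ to $K_n^{\ur}(U)$. For a smooth curve $B$ over a field $F$, the localization sequence gives
\begin{equation}\label{SK1}
\HM^3(B,2)=\coker\Big(\partial:K_2(F(B))\to\bigoplus_{P}K_1(\kappa(P))\Big),
\end{equation}
where $P$ runs over the closed points. We write $(P,a)$ for the element $a$ of the summand indexed by $P$. By the projection formula, the product of a unit $f$ on $B$ with the class $[P]\in\HM^2(B,1)$ is $(P,f(P))$.

\subsection{Logarithmic forms}

For a subfield $k\subset\C$ and a complex variety $X$ we have the map
\[
\dlog_k:K_n(\C(X))\to\Omega^n_{\C(X)/k},\qquad \{f_1,\dots,f_n\}\mapsto \frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}.
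\]
We write $\dlog$ for $\dlog_\C$. Let $X$ be smooth and let $Z\subset X$ be a prime divisor with local ring $\cO$ and uniformizer $\pi$. The module $\Omega_{\cO/k}$ is free. It has a basis consisting of $d\pi$ and of forms which restrict to a basis of $\Omega_{\C(Z)/k}$. Hence a form
\[
\frac{d\pi}{\pi}\wedge\alpha+\beta,\qquad \alpha,\beta\in\Omega^\bullet_{\cO/k},
\]
has a well-defined residue $\res_Z:=\alpha|_Z\in\Omega^\bullet_{\C(Z)/k}$, which vanishes if and only if the form lies in $\Omega^\bullet_{\cO/k}$.

\begin{lemma}\label{residue}
For $\xi\in K_n(\C(X))$ the form $\dlog_k\xi$ has the above shape, and $\res_Z\dlog_k\xi=\dlog_k\partial_Z\xi$.
\end{lemma}

\begin{proof}
The space $K_n(\C(X))$ is spanned by the symbols $\{\pi,u_2,\dots,u_n\}$ and $\{u_1,\dots,u_n\}$ with $u_i\in\cO^\times$, and for these the assertion is clear.
\end{proof}

Let $U=X\setminus D$, where $X$ is smooth and projective and $D$ has simple normal crossings. By Deligne \cite[3.2]{De}, the forms in $H^0(X,\Omega^n_X(\log D))$ are closed and map isomorphically onto $F^nH^n(U,\C)$. This is compatible with shrinking $U$. We therefore view $\Hdg^n(U)$ as a space of differential forms, inside $\Omega^n_{\C(U)/\C}$.

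\begin{lemma}\label{forms}
Let $n\ge1$.

{\rm (a)} If $\xi\in\HM^n(U,n)$ has image $\xi'\in K_n^{\ur}(U)$, then $\cl(\xi)=\dlog\xi'$.

{\rm (b)} An element of $\Hdg^n(U)$ which is regular on $X$ is zero.
\end{lemma}

\begin{proof}
(a) After shrinking $U$, the class $\xi$ is a linear combination of products of units. Then $\dlog\xi'$ is a logarithmic form with cohomology class $\cl(\xi)$.

(b) The image of $H^n(X)$ in $H^n(U)$ is pure of weight $n$, so it contains no copy of $\Q(-n)$.
\end{proof}

By (a), a Hodge class which does not lie in $\dlog K_n^{\ur}(U)$ is not in the image of $\cl$. We shall prove Theorems \ref{int-surface} and \ref{int-all} in this stronger form.

\section{Hodge classes of degree at least three}

\subsection{A motivating example}

Let $F$ be any field and let $s,t\in F\setminus\{0,1\}$. Let $U_{s,t}\subset\Gm^2\times\A^3$, with coordinates $(x,y;z,u,v)$, be defined by
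\[
(x-1)(x-s)=zu,\qquad (y-1)(y-t)=zv .
\]
The open subset $z\ne0$ is the torus $\Gm^3$ with coordinates $z,x,y$. Along $z=0$ the functions $z,u,v$ are \'etale coordinates, because both quadratic polynomials have simple roots. So $U_{s,t}$ is a smooth affine rational threefold. The divisor $z=0$ is the disjoint union of four planes $E_P\cong\A^2$, lying over the points $P=(1,1),(s,1),(1,t),(s,t)$ of $\Gm^2$.

By the Gysin sequence, $U_{s,t}$ and $\Gm^3$ have the same Betti or geometric $\ell$-adic cohomology in degree three. In particular $H^3(U_{s,t},\Q(3))=\Q$ as a Hodge structure if $F=\C$, and $H^3(U_{s,t}\otimes\overline F,\Q_\ell(3))=\Q_\ell$ as a Galois module if $\ell$ is invertible in $F$.

\begin{proposition}\label{example}
In either theory, the cycle class map on $\HM^3(U_{s,t},3)$ is non-zero if and only if $\{s,t\}=0$ in $K_2(F)$.
\end{proposition}

\begin{proof}
We have the exact localization sequence
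\[
\HM^3(U_{s,t},3)\to\HM^3(\Gm^3,3)\to\bigoplus_P\HM^2(E_P,2)=\bigoplus_PK_2(F).
\]
The motivic cohomology of a split torus is free over that of $F$, on the products of distinct coordinates. So an element of the middle group has the form $\xi=\{z\}\cdot\beta+\gamma$, where $\beta$ and $\gamma$ come from $\Gm^2$ and
\[
\beta=r\{x,y\}+\{x,b\}+\{a,y\}+c,\qquad r\in\Q,\quad a,b\in K_1(F),\quad c\in K_2(F).
\]
Its cycle class is $r$ times the generator $\cl\{z,x,y\}$. Since $\beta$ and $\gamma$ extend to $U_{s,t}$, the residue of $\xi$ along $E_P$ is $\pm\beta(P)$. Now
\[
\beta(s,t)-\beta(s,1)-\beta(1,t)+\beta(1,1)=r\{s,t\}.
\]
If $\{s,t\}\neq0$, the vanishing of the four residues forces $r=0$. If $\{s,t\}=0$, the four residues of $\{z,x,y\}$ vanish, so this class extends to $U_{s,t}$.
\end{proof}

\begin{corollary}\label{cor-example}
{\rm (a)} For $t\in\C\setminus\{0,1\}$, the Beilinson--Hodge conjecture holds in degree three for $U_{2,t}$ if and only if $t$ is algebraic.

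{\rm (b)} Let $U=U_{2,t}$ over $F=\Q(t)$, or $U=U_{s,t}$ over $F=\mathbb F_p(s,t)$, with $s,t$ indeterminates. Then the map
\[
\HM^3(U,3)\otimes\Q_\ell\to H^3(U\otimes\overline F,\Q_\ell(3))^{\Gal(\overline F/F)}=\Q_\ell
\]
is zero.
\end{corollary}

\begin{proof}
In (b), the tame symbol of $\{2,t\}$ (resp.\ $\{s,t\}$) at $t=0$ is $1/2$ (resp.\ $1/s$), which is not a root of unity. For a subfield $F\subset\C$ the map $K_2(F)\to K_2(\C)$ is injective: an element of the kernel dies on a smooth $F$-algebra, hence on a finite extension of $F$, and one takes the norm. This gives (a) for transcendental $t$. For algebraic $t$ we use Garland's theorem \cite{Ga} that $K_2$ of a number field vanishes rationally.
\end{proof}

\subsection{Values of forms at generic points}

Let $k\subset\C$ be a countable algebraically closed subfield, let $Z_0$ be a smooth variety over $k$ and put $Z=Z_0\otimes_k\C$. Then
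\begin{equation}\label{split}
\Omega^\bullet_{Z/k}=\Omega^\bullet_{Z/\C}\otimes_\C\Omega^\bullet_{\C/k}.
\end{equation}
A point $P\in Z(\C)$ is a $k$-morphism $\operatorname{Spec}\C\to Z_0$, so it induces a $\C$-linear map $T_P^*Z\to\Omega_{\C/k}$. The pull-back of forms along $P$ is given by
\[
P^*(\eta\otimes\mu)=\eta(P)\wedge\mu\in\Omega^\bullet_{\C/k},
\]
where the value $\eta(P)\in\bigwedge T_P^*Z$ is sent to $\Omega^\bullet_{\C/k}$ by this map.

\begin{definition}
Points $P_1,\dots,P_m\in Z(\C)$ are \emph{independent} if $(P_1,\dots,P_m)$ lies over the generic point of $Z_0^m$.
\end{definition}

Such points exist for every $m$, as $\C$ has infinite transcendence degree over $k$. For independent points the map $\bigoplus_iT^*_{P_i}Z=\Omega_{k(Z_0^m)/k}\otimes\C\to\Omega_{\C/k}$ is injective.

\begin{lemma}\label{evaluation}
Let $W_0\subset H^0(Z_0,\Omega^\bullet_{Z_0/k})$ be a finite-dimensional subspace and $W=W_0\otimes_k\C$. Let $e\geq 0$ and let $P_1,\dots,P_m$ be independent, with $m\ge\dim W+e$. If
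\[
\rho\in W\otimes_\C\bigoplus_{b\le e}\Omega^b_{\C/k}
\]
satisfies $P_i^*\rho=0$ for all $i$, then $\rho=0$.
\end{lemma}

\begin{proof}
Put $r=\dim W$. Consider the $r$-tuples of points of $Z$ at which no non-zero element of $W$ vanishes simultaneously. They form an open subset of $Z^r$ defined over $k$. It is non-empty, since the points can be chosen one after the other so as to lower the dimension of the space of vanishing forms. So no non-zero element of $W$ vanishes at $r$ of the points $P_i$.

Let $V_i=T^*_{P_i}Z$. Choose bases of the $V_i$ and complete their union to an ordered basis of $\Omega_{\C/k}$. Write $\rho=\sum_\mu\eta_\mu\otimes\mu$, a finite sum over exterior monomials $\mu$ in this basis, with $\eta_\mu\in W$. Suppose that $\rho\ne0$ and choose $\mu$ of maximal degree with $\eta_\mu\ne0$. As $\mu$ has degree at most $e$, there are at least $r$ indices $i$ such that $\mu$ has no factor in $V_i$. Fix one of them.

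The space $\Omega^\bullet_{\C/k}$ is the direct sum of the spaces $(\bigwedge V_i)\wedge\nu$, where $\nu$ runs over the monomials with no factor in $V_i$. The term $\eta_{\mu'}(P_i)\wedge\mu'$ of $P_i^*\rho$ lies in the summand whose index is obtained from $\mu'$ by deleting the factors in $V_i$. If this index is $\mu$ and $\eta_{\mu'}\neq0$, then $\mu'=\mu$ by maximality. Hence $\eta_\mu(P_i)=0$. As this holds for $r$ indices, we get $\eta_\mu=0$, a contradiction.
\end{proof}

\subsection{Adding affine spaces at the boundary}

\begin{theorem}\label{all}
Let $U$ be a smooth complex variety of dimension $d\ge3$. There is a smooth variety $U'\supset U$, such that $U'\setminus U$ is a finite disjoint union of copies of $\A^{d-1}$ and such that for all $n\ge3$:
\begin{itemize}
\item[\rm (a)] $H^n(U',\Q)\to H^n(U,\Q)$ is an isomorphism of mixed Hodge structures;
\item[\rm (b)] $\Hdg^n(U')\cap\dlog K_n^{\ur}(U')=0$.
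\end{itemize}
\end{theorem}

For $d\le2$ we have $\Hdg^n(U)=0$ for all $n\ge 3$, so this implies Theorem \ref{int-all}.

\begin{proof}
Write $U=X\setminus D$ with $X$ smooth and projective and $D=\bigcup D_j$ a simple normal crossing divisor. Choose a countable algebraically closed field $k\subset\C$ over which $X$ and the components $D_j$ are defined. Let $Z_j$ be the complement in $D_j$ of the other components. Let $W_j$ be the finite-dimensional space of forms of all degrees on $D_j$ with logarithmic poles along $D_j\setminus Z_j$. On each $Z_j$ choose $\dim W_j+d-1$ independent points.

Blow up $X$ at all these points and let $U'$ be the complement of the strict transform of $D$. Over each chosen point $P$ it contains a divisor $E_P\cong\PP^{d-1}\setminus\PP^{d-2}$, and these divisors make up $U'\setminus U$. In the Gysin sequence
\[
\bigoplus_PH^{n-2}(E_P)(-1)\to H^n(U')\to H^n(U)\to\bigoplus_PH^{n-1}(E_P)(-1)
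\]
the outer terms vanish for $n\ge3$. This proves (a).

For (b) we may assume $n\le d$. Let $\xi\in K_n^{\ur}(U')$. By Lemma \ref{residue}, the form $\dlog_k\xi$ is regular in codimension one on $U$ and has logarithmic poles along the $D_j$. The $D_j$ have local equations defined over $k$, and the sheaves $\Omega^a_X(\log D)$ are locally free. So the decomposition \eqref{split} gives
\[
\dlog_k\xi\in\bigoplus_{a+b=n}H^0(X,\Omega^a_X(\log D))\otimes_\C\Omega^b_{\C/k}.
\]
Its residue $\rho_j$ along $D_j$ therefore lies in $W_j\otimes\bigoplus_{b\le d-1}\Omega^b_{\C/k}$.

Let $P\in Z_j$ be one of the chosen points and let $z$ be a local equation of $D_j$. Near $P$ we have $\dlog_k\xi=\frac{dz}z\wedge\alpha+\beta$ with $\alpha,\beta$ regular and $\alpha|_{D_j}=\rho_j$. The function $z$ vanishes to order one along $E_P$, and $E_P$ is mapped to $P$. Hence the residue of $\dlog_k\xi$ along $E_P$ is the image of $P^*\rho_j$ under the injection $\Omega^{n-1}_{\C/k}\to\Omega^{n-1}_{\C(E_P)/k}$. This residue vanishes, because $\partial_{E_P}\xi=0$. By Lemma \ref{evaluation} we get $\rho_j=0$ for all $j$.

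It follows that $\dlog\xi$ is regular on $X$. If it is a Hodge class, it is zero by Lemma \ref{forms} (b).
\end{proof}

\section{The conjecture for $K_2$ and for open subsets of affine space}

We construct the surface of Theorem \ref{int-surface} in the first subsection and show in the second that its Hodge class is not motivic. The third subsection deduces Theorem \ref{int-affine}.

\subsection{A torsor over a hyperelliptic curve}

Let $C$ be the smooth projective curve over $\Qbar$ with equation $y^2=h(x)$, where $h$ is square-free of odd degree at least $5$. Let $\infty$ be its point at infinity and $J$ its Jacobian. For $P\in C(\Qbar)$ we write $\langle P\rangle$ for the class of $P-\infty$ in $J(\Qbar)\otimes\Q$. The hyperelliptic involution changes $\langle P\rangle$ into $-\langle P\rangle$.

\begin{lemma}\label{lambda}
There are points $P_1,\dots,P_r\in C(\Qbar)\setminus\{\infty\}$, not necessarily distinct, such that $\lambda:=\sum_i\langle P_i\rangle$ satisfies
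\begin{equation}\label{condition}
\lambda\notin\Q\cdot\langle R\rangle\qquad\text{for all }R\in C(\Qbar).
\end{equation}
\end{lemma}

\begin{proof}
We use the Mordell--Lang theorem for curves, due to Faltings and Raynaud (see \cite{McQ}): a curve of genus at least two has only finitely many points in any subgroup of finite rank of $J(\Qbar)$. In particular $J(\Qbar)\otimes\Q$ has infinite dimension. Choose a plane $\Pi$ in it. Only finitely many $R$ have $\langle R\rangle\in\Pi$. Any non-zero $\lambda\in\Pi$ outside the lines they span satisfies \eqref{condition}. After scaling, $\lambda$ comes from a point of $J(\Qbar)$, and by Riemann--Roch this point is the class of a divisor $\sum_i(P_i-\infty)$.
\end{proof}

We fix such points and put $x_i=x(P_i)$ and $\Lambda=\sum_iP_i$. Note that $\lambda\neq0$. Let $t\in\C$ be transcendental and consider the affine curve
\[
B:=C\setminus x^{-1}(\{t,\infty\})
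\]
over $\Qbar(t)$. Over $\C$ we have removed $\infty$ and two points $Q,Q'$, which are exchanged by the hyperelliptic involution. The points $P_i$ lie in $B$, and $x-t$ is a unit on $B$.

Let $p:V\to B$ be the total space of the line bundle $\cO(\Lambda)$. Identify $B$ with its zero section and put
\[
U:=V\setminus B .
\]
This is a $\Gm$-torsor over $B$, hence a smooth affine surface. Unless indicated otherwise we consider $B$, $V$ and $U$ over $\C$. Dividing a vector by the canonical section of $\cO(\Lambda)$ gives a rational function $w$ on $V$, with
\begin{equation}\label{divw}
\C(V)=\C(C)(w),\qquad \operatorname{div}(w)=B-p^*\Lambda .
\end{equation}
We put
\[
\omega:=\frac{dw}{w}\wedge\frac{dx}{x-t}=\dlog\{w,x-t\}.
\]

\begin{lemma}\label{omega}
The form $\omega$ is regular on $U$, and $\Hdg^2(U)=\Q\cdot\omega$.
\end{lemma}

\begin{proof}
The form $\omega$ does not change if $w$ is multiplied by a rational function on the curve $B$. Locally over $B$ we may therefore replace $w$ by a fibre coordinate. So $\omega$ is regular on $U$ and has a logarithmic pole along the zero section, with residue $dx/(x-t)$.

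Since $V$ has the cohomology of an affine curve, $H^2(V)=H^3(V)=0$. Hence the residue map
\[
H^2(U,\Q(2))\to H^1(B,\Q(1))
\]
is an isomorphism of mixed Hodge structures. By the case $n=1$ of the conjecture, $\Hdg^1(B)$ is spanned by the classes of units. The point $Q$ is not defined over $\Qbar$, so $Q-\infty$ is not torsion in $J$, and $\Hdg^1(B)$ is spanned by $dx/(x-t)$. Thus $\Hdg^2(U)$ is spanned by the cohomology class of $\omega$. The logarithmic form attached to this class is $\omega$ itself, as one sees on the open set where $w$ is a unit.
\end{proof}

\begin{theorem}\label{surface}
There is no $\xi\in K_2^{\ur}(U)$ with $\dlog\xi=\omega$. In particular the map $\cl:\HM^2(U,2)\to\Hdg^2(U)=\Q\cdot\omega$ is zero.
\end{theorem}

The proof has three steps. From $\xi$ we first obtain a constant $c$ such that $c\,(x-t)\cdot[\Lambda]$ vanishes in $\HM^3(B,2)$ (Lemma \ref{base}). Next we show that $c$ can be taken to be an algebraic function of $t$ (Lemma \ref{special}). Finally we compute the divisor of this function and find that its degree is positive.

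\subsection{Proof of Theorem \ref{surface}}

Suppose that $\xi\in K_2^{\ur}(U)$ satisfies $\dlog\xi=\omega$.

\subsubsection{Reduction to the base curve}

\begin{lemma}\label{base}
There is $c\in K_1(\C)$ such that $f:=c\,(x-t)$ satisfies $f\cdot[\Lambda]=0$ in $\HM^3(B,2)$.
\end{lemma}

\begin{proof}
Let $f=\partial_B\xi$ be the tame symbol along the zero section. By Lemma \ref{residue} we have $\dlog f=dx/(x-t)$, so $f=c\,(x-t)$ with $c\in K_1(\C)$. Put
\[
\theta:=\xi-\{w,f\}\in K_2(\C(C)(w)).
\]
As $f$ is a unit on $V$ (with rational exponents), \eqref{divw} shows that $\theta$ has trivial tame symbol along every curve in $V$ which dominates $B$. Along a fibre $p^{-1}(P)$ its tame symbol is the constant $f(P)^{n_P}$, where $n_P$ is the multiplicity of $P$ in $\Lambda$. By (K2), $\theta$ comes from an element of $K_2(\C(C))$. Since $p$ is smooth, the tame symbol of this element at $P\in B$ is $f(P)^{n_P}$. So $\sum_i(P_i,f(P_i))$ is zero in the cokernel \eqref{SK1}.
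\end{proof}

\subsubsection{Specialization of the constant}

\begin{lemma}\label{special}
There are a finite extension $F$ of $\Qbar(t)$ over which $Q$ and $Q'$ are rational, elements $c,a,a',a''\in K_1(F)$ and an element $\theta\in K_2(F(C))$ such that
\begin{equation}\label{relation}
\partial\theta=\sum_i\big(P_i,\,c\,(x_i-t)\big)+(Q,a)+(Q',a')+(\infty,a'')
\end{equation}
on the projective curve $C_F$.
\end{lemma}

\begin{proof}
Let $k$ be the algebraic closure of $\Qbar(t)$ in $\C$. The field $\C$ is the filtered union of its smooth $k$-subalgebras $R$. For $R$ large enough, the element $c$ of Lemma \ref{base} lies in $R^\times\otimes\Q$ and the relation $c\,(x-t)\cdot[\Lambda]=0$ holds in $\HM^3(B_R,2)$. We pull it back along a $k$-point of $\operatorname{Spec}R$. This gives the same relation in $\HM^3(B_k,2)$, with a new constant $c\in K_1(k)$.

By \eqref{SK1} there is $\theta\in K_2(k(C))$ whose boundary on $B_k$ is $\sum_i(P_i,c\,(x_i-t))$. Let $a,a',a''$ be its tame symbols at $Q,Q',\infty$. All these data are defined over a finite extension $F$ of $\Qbar(t)$. The equality \eqref{relation} holds over $F$ because it holds over $k$.
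\end{proof}

\subsubsection{Residues in the parameter}

Let $T$ be the smooth projective curve over $\Qbar$ with function field $F$. We identify a point $v\in T(\Qbar)$ with its valuation $v:K_1(F)\to\Q$. The points $P_i,Q,Q',\infty$ of $C(F)$ are morphisms $T\to C$. The first and the last are constant, and $x\circ Q=x\circ Q'=t$.

We consider $\theta$ as a symbol on the surface $C\times T$. Its tame symbols along the curves dominating $T$ are given by \eqref{relation}. They are supported on the graphs of the above morphisms, and each graph is isomorphic to $T$. All other curves are fibres $C\times\{v\}$. By (K1), the part of the zero-cycle $\partial\partial\theta$ lying on $C\times\{v\}$ vanishes. This says that
\[
\sum_iv\big(c\,(x_i-t)\big)P_i+v(a)\,Q(v)+v(a')\,Q'(v)+v(a'')\,\infty=-\operatorname{div}\big(\partial_{C\times\{v\}}\theta\big)
\]
as divisors on $C$ with rational coefficients. Passing to $J(\Qbar)\otimes\Q$ we obtain
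\begin{equation}\label{main}
v(c)\,\lambda+\sum_iv(x_i-t)\langle P_i\rangle+\big(v(a)-v(a')\big)\langle Q(v)\rangle=0 .
\end{equation}

Suppose first that $v(t)\ge0$. If $v(x_i-t)\ne0$, then $x(P_i)=x(Q(v))$, so that $\langle P_i\rangle=\pm\langle Q(v)\rangle$. Thus \eqref{main} shows that $v(c)\lambda\in\Q\cdot\langle Q(v)\rangle$. By \eqref{condition} we get $v(c)=0$.

Suppose next that $v(t)<0$. Then $Q(v)=\infty$ and $v(x_i-t)=v(t)$ for all $i$. So \eqref{main} reads $(v(c)+v(t))\lambda=0$, and $v(c)=-v(t)>0$.

The function $t$ has a pole on $T$, so $\sum_vv(c)>0$. But this sum vanishes for every $c\in K_1(F)$. This contradiction proves the first assertion of Theorem \ref{surface}. The second follows from Lemmas \ref{forms} (a) and \ref{omega}. \qed

\subsection{The complement of a surface in $\A^3$}

We keep the surface $U$ and the form $\omega$.

\begin{lemma}\label{projection}
There is a finite morphism $\nu:U\to\A^3$, defined over $\Qbar(t)$, which is birational onto its image and under which distinct irreducible curves have distinct images.
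\end{lemma}

\begin{proof}
Choose a closed embedding of $U$ into an affine space over $\Qbar(t)$. Let $\phi:U\to\A^N$ be the closed embedding given by all monomials of degree $1$, $2$ and $3$ in its coordinates. On the complement of the diagonal $\Delta$ consider
\[
\psi:(U\times U)\setminus\Delta\to\PP^{N-1},\qquad (q_1,q_2)\mapsto[\phi(q_1)-\phi(q_2)].
\]
Polynomials of degree at most $3$ take arbitrary values on any set of at most four points. So $\psi(q_1,q_2)$ determines the set $\{q_1,q_2\}$, and the image of $\psi$ has dimension $4$.

Let $l:\A^N\to\A^3$ be a general linear map, which we may take to have rational coefficients, and put $\nu=l\circ\phi$. The linear space $\PP(\ker l)$ has codimension $3$ in $\PP^{N-1}$. It misses the curve at infinity of $\phi(U)$, so $\nu$ is finite. By Bertini's theorem \cite[\S 6]{Jo}, under a morphism from an irreducible variety to projective space, the preimage of a general linear space whose codimension $e$ is less than the dimension of the image is irreducible of codimension $e$. Hence
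\[
\Gamma:=\psi^{-1}(\PP(\ker l))=\{(q_1,q_2)\mid q_1\ne q_2,\ \nu(q_1)=\nu(q_2)\}
\]
is an irreducible curve. In particular $\nu$ is generically injective, hence birational onto its image. If two distinct irreducible curves had the same image, each of them would be the closure of the first projection of $\Gamma$, which is absurd.
\end{proof}

\begin{theorem}\label{affine}
Let $Y=\nu(U)$ and $W=\A^3\setminus Y$. For every $n\ge3$ the Beilinson--Hodge conjecture fails in degree $n$ for the open subset $W\times\Gm^{n-3}$ of $\A^n$.
\end{theorem}

\begin{proof}
We begin with $n=3$. Borel--Moore homology carries functorial mixed Hodge structures (see \cite[\S6]{Ja}), and we have morphisms
\[
H^2(U,\Q(2))=H_2^{\BM}(U,\Q)\xrightarrow{\nu_*}H_2^{\BM}(Y,\Q)\xleftarrow{\ \sim\ }H_3^{\BM}(W,\Q)=H^3(W,\Q(3)).
\]
The second arrow is the boundary map. It is an isomorphism because $H_2^{\BM}(\A^3)=H_3^{\BM}(\A^3)=0$. So $\omega$ gives a class $\alpha\in\Hdg^3(W)$. After possibly changing its sign, the residue of $\alpha$ on a small dense open subset of $Y$ is the cohomology class of $\omega$.

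Suppose that $\alpha=\dlog\Xi$ with $\Xi\in K_3^{\ur}(W)$, and put
\[
\xi:=\partial_Y\Xi\in K_2(\C(Y))=K_2(\C(U)).
\]
By Lemma \ref{residue}, $\dlog\xi=\res_Y\alpha$. On a small open set, $\dlog\xi$ and $\omega$ are thus logarithmic forms with the same cohomology class, so $\dlog\xi=\omega$.

Let $Z\subset U$ be an irreducible curve. As $\omega$ is regular on $U$, Lemma \ref{residue} gives $\dlog\partial_Z\xi=0$, so that $\partial_Z\xi\in K_1(\C)$. On the other hand, $Y$ is the only prime divisor of $\A^3$ along which $\Xi$ can have a non-trivial tame symbol, $U$ is the normalization of $Y$, and $Z$ is the only curve in $U$ above $\nu(Z)$. By (K1), the norm of $\partial_Z\xi$ from $\C(Z)$ to $\C(\nu(Z))$ is trivial. On the rational vector space $K_1(\C)$ this norm is multiplication by the degree, so $\partial_Z\xi$ is trivial. Therefore $\xi\in K_2^{\ur}(U)$, which contradicts Theorem \ref{surface}. By Lemma \ref{forms} (a), $\alpha$ is not in the image of $\cl$.

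For $n>3$, let $z_4,\dots,z_n$ be the coordinates on $\Gm^{n-3}$. Then $\alpha\wedge\dlog\{z_4,\dots,z_n\}$ is a Hodge class on $W\times\Gm^{n-3}$. If it had a lift to motivic cohomology, the iterated residue of this lift along $z_n=0,\dots,z_4=0$ would be a lift of $\pm\alpha$.
\end{proof}

\end{document}
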